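\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\udisk}{\mathbb{D}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\lk}{\overline{\kappa}}

\title{Affine surfaces with the density property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a smooth affine surface with the density property or the volume density property either carries an $\Aff^1$-fibration or is a finite unramified quotient of a log Calabi--Yau surface, and that its boundary divisor can be brought into one of a short list of shapes. Its fundamental group at infinity is virtually polycyclic or a free product of two finite groups. The vector fields and automorphisms involved are not assumed to be algebraic. As applications, $\CC^2$ is the only contractible affine surface with either property, and most Danielewski surfaces $x^ny=p(z)$ have neither, although they are Oka.
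\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Andrist and Wold \cite{AW} constructed proper holomorphic immersions of all open Riemann surfaces into Stein surfaces with the density property or the volume density property. Here we ask which surfaces satisfy this hypothesis, and we show that among algebraic surfaces very few can.

All surfaces are connected. We call a smooth affine surface \emph{log Calabi--Yau} if it has a nowhere vanishing algebraic $2$-form with at most logarithmic poles at infinity, and we write $\lk$ for the logarithmic Kodaira dimension.

\begin{theorem*}[\ref{thm:main}]
Let $X$ be a smooth affine surface with the density property or the volume density property.
\begin{itemize}
\item[(a)] Either $X$ carries an $\Aff^1$-fibration, or a finite unramified covering of $X$ is log Calabi--Yau. In particular $\lk(X)\le 0$.
\item[(b)] The fundamental group of $X$ at infinity is virtually polycyclic or a free product of two finite groups.
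\end{itemize}
\end{theorem*}

The full statement in Section \ref{sec:main} lists the possible boundary divisors. It comes from a single obstruction, which applies to every compactifiable Stein surface. The fundamental group at infinity makes each component of the boundary into an orbifold. If one of these orbifolds is hyperbolic, then a covering of a neighbourhood of infinity carries a non-constant bounded plurisubharmonic function, and the two density properties forbid this.

\medskip

Our first motivation is the classification problem in Anders\'en--Lempert theory. The density property is known for $\CC^2$ and $\CC^*\times\CC$ \cite{AL,V1}, for the surfaces $xy=p(z)$ \cite{KK}, for Gizatullin surfaces with a reduced degenerate fibre \cite{A1}, and for some surfaces $x^2y=a(z)+xb(z)$ \cite{L}. The volume density property is known for $\CC^*\times\CC^*$ \cite{V1}. See \cite{FK} for a survey, and \cite{A2} for Markov-type surfaces.

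The closest earlier results in the opposite direction concern algebraic symmetries. Gizatullin \cite{Gi} described the boundaries of affine surfaces that are quasi-homogeneous under algebraic automorphisms. Kaliman, Kutzschebauch and Leuenberger \cite{KKL} did the same for the group generated by the flows of complete algebraic vector fields. These results do not apply to the holomorphic density properties, since complete holomorphic vector fields have not been classified even on $\CC^2$. Surfaces with $\lk=2$ are excluded by Sakai's theorem \cite{Sa}. Beyond this and the Oka property, we know of no earlier restriction on the boundary.

\medskip

Secondly, T\'oth and Varolin \cite{TV} asked whether a Stein manifold with the density property that is diffeomorphic to $\CC^n$ must be biholomorphic to it; a counterexample has recently been announced in \cite{Gor}. For affine surfaces the answer is positive by Ramanujam's theorem \cite{R}. There are, however, many contractible affine surfaces that are not diffeomorphic to $\CC^2$, and we can rule out all of them.

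\begin{theorem*}[\ref{thm:plane}]
A smooth affine surface with the integral homology of a point and with the density property or the volume density property is isomorphic to $\CC^2$.
\end{theorem*}

Thirdly, it is asked in \cite{AW} whether the density properties can be replaced by the Oka property. The main step of that paper enlarges a holomorphic disc while keeping it away from a holomorphically convex compact set. This step, and also Kusakabe's theorem \cite{Ku} on complements of such sets, fail for very simple Oka surfaces.

\begin{theorem*}[\ref{thm:daniel}]
Let $p$ be a polynomial of degree $d$ with simple roots, and let $d(n-1)>2n$. The Oka surface $X=\{x^ny=p(z)\}$ has neither the density property nor the volume density property, and $X\setminus K$ is not Oka for any sufficiently large compact set $K$.
\end{theorem*}

Finally, we say what is not proved here. Our conditions are necessary, and we do not claim that they are sufficient. They do not distinguish between the two density properties, and they say nothing about Stein surfaces without a compactification.

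The use of the group at infinity goes back to Mumford \cite{Mu} and Ramanujam \cite{R}, and the computation of $\lk$ uses Fujita's bark \cite{Fu}. The principle that non-amenable coverings carry bounded harmonic functions is due to Lyons and Sullivan \cite{LS}; we need a subharmonic variant, which we construct by hand.

\section{Density property}\label{sec:density}

The following notions are due to Varolin \cite{V1}.

\begin{definition}
A complex manifold $X$ has the \emph{density property} if its complete holomorphic vector fields generate a dense subalgebra of the Lie algebra of all holomorphic vector fields. It has the \emph{volume density property} if, for some holomorphic volume form $\omega$, the same is true within the Lie algebra of holomorphic vector fields preserving $\omega$.
\end{definition}

In this section $X$ is a connected Stein manifold of dimension at least $2$ with one of these properties, equipped with a Riemannian distance. We use the Anders\'en--Lempert theorem \cite{AL,FR,V1} in the form given in Section 2 of \cite{AW}.

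\begin{theorem}\label{thm:AL}
Let $\Omega\subset X$ be a Stein open set, and let $\Phi_t:\Omega\to X$, $t\in[0,1]$, be a $\mathcal C^1$ isotopy of injective holomorphic maps with Runge images and $\Phi_0=\id$. In the volume case assume that every $\Phi_t$ preserves $\omega$, and that each component of $\Omega$ is contractible or is fixed pointwise by the isotopy. Then $\Phi_t$ can be approximated, uniformly in $t$ and on compact subsets of $\Omega$, by a continuous family $\alpha_t$ of automorphisms of $X$ with $\alpha_0=\id$.
\end{theorem}

The next lemma is Varolin's transitivity argument \cite{V2}, with the isotopy retained.

\begin{lemma}\label{lem:move}
Let $L\subset X$ be a holomorphically convex compact set, let $\gamma:[0,1]\to X\setminus L$ be a path, and let $\varepsilon>0$. There is a continuous family $\alpha_t$ of automorphisms of $X$ with $\alpha_0=\id$ such that, for all $t$, the map $\alpha_t$ is $\varepsilon$-close to the identity on $L$ and the point $\alpha_t(\gamma(0))$ is $\varepsilon$-close to $\gamma(t)$.
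\end{lemma}

\begin{proof}
We may assume that $\gamma$ is smooth. Let $L'$ be a holomorphically convex compact neighbourhood of $L$ that misses $\gamma$. For each point $a$ of $\gamma$ the set $L'\cup\{a\}$ is holomorphically convex. Hence there are a Stein neighbourhood $\Omega_0$ of $L'$ and a coordinate ball $B$ around $a$, disjoint from $\Omega_0$, such that $\Omega_0\cup B'$ is Runge for every ball $B'\subset B$. In the volume case we choose the coordinates so that $\omega$ is standard.

Divide $\gamma$ into finitely many pieces, each contained in such a ball $B$. For each piece apply Theorem \ref{thm:AL} to the isotopy that is the identity on $\Omega_0$ and translates a small ball along the piece. Composing sufficiently good approximations gives $\alpha_t$.
\end{proof}

\begin{proposition}\label{prop:liouville}
Let $K\subset X$ be a holomorphically convex compact set, and let $\widetilde U$ be a connected covering of $U=X\setminus K$. Then every bounded continuous plurisubharmonic function $u$ on $\widetilde U$ is constant.
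\end{proposition}

\begin{proof}
Assume that $0\le u\le1$. Let $\tilde p,\tilde q\in\widetilde U$ lie over distinct points $p,q$. By symmetry and continuity it is enough to prove $u(\tilde q)\le u(\tilde p)$.

Choose a unit coordinate ball $\BB\subset\subset U$ centred at $p$, and put $f_0(\zeta)=(\zeta,0,\dots,0)$ for $\zeta$ in the unit disc $\udisk$. Choose a path $\sigma$ in $U$ whose lift joins $\tilde p$ to $\tilde q$, which starts along $f_0([0,1/2])$, and which never returns to $p$. Let $K'$ be a holomorphically convex compact neighbourhood of $K$ that misses $\overline\BB\cup\sigma$. For small $\delta>0$ the set $L=K'\cup\delta\overline\BB$ is holomorphically convex, and it misses the part $\gamma$ of $\sigma$ that begins at $f_0(2\delta)$.

Let $\alpha_t$ be given by Lemma \ref{lem:move}. If $\varepsilon$ is small, then $\alpha_t(bK')$ never meets $K$, so $K\subset\alpha_t(K')$ for all $t$. As $\alpha_t$ is injective, the discs $f_t=\alpha_t\circ f_0$ lie in $U$. Lift this homotopy to $\tilde f_t:\udisk\to\widetilde U$ with $\tilde f_0(0)=\tilde p$. As $\varepsilon\to0$, the map $\tilde f_1$ tends to $\tilde f_0$ uniformly on $\{|\zeta|\le\delta\}$, and $\tilde f_1(2\delta)$ tends to $\tilde q$.

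The function $u\circ\tilde f_1$ is subharmonic on $\udisk$ with values in $[0,1]$. The maximum principle on the annulus $\{\delta<|\zeta|<1\}$ gives
\[
u(\tilde f_1(2\delta))\le\max_{|\zeta|\le\delta}u(\tilde f_1(\zeta))+\frac{\log 2}{\log(1/\delta)}.
\]
Let first $\varepsilon\to0$ and then $\delta\to0$.
\end{proof}

\section{The hyperbolic case}\label{sec:hyp}

Let $Z$ be a connected compact curve with simple normal crossings in a complex surface. A \emph{regular neighbourhood} $N$ of $Z$ is an open neighbourhood obtained by plumbing disc bundles over its components. Put
\[
G(Z)=\pi_1(N\setminus Z).
\]
If $Z$ is the boundary of a surface $X$ in a compactification, this is the fundamental group of $X$ at infinity.

Let $p$ be a node of $Z$ at which the components $C$ and $C'$ meet. Their meridians $\mu_C,\mu_{C'}$, taken near $p$, commute in $G(Z)$. Let $m(C,p)$ be the least positive integer $m$ such that $\mu_{C'}^m$ is a power of $\mu_C$, and put $m(C,p)=\infty$ if there is none.

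\begin{definition}
The component $C$, of genus $g(C)$, is \emph{hyperbolic} if the number
\[
\chi(C)=2-2g(C)-\sum_{p}\Bigl(1-\frac1{m(C,p)}\Bigr)
\]
is negative. The sum is over the nodes of $Z$ on $C$.
\end{definition}

This section is devoted to the following result.

\begin{proposition}\label{prop:psh}
If $Z$ has a hyperbolic component, then it has a regular neighbourhood $N$ with the following property. The universal covering of $N\setminus Z$ carries a bounded continuous plurisubharmonic function which, for every neighbourhood $N'\subset N$ of $Z$, is non-constant on the preimage of $N'\setminus Z$.
\end{proposition}

We begin with a lemma in one variable. For $s\in\udisk$ put $\phi_s(z)=(z-s)/(1-\bar sz)$ and $\udisk(s,\rho)=\{|\phi_s|<\rho\}$.

\begin{lemma}\label{lem:flat}
Let $\Sigma\subset\udisk$ and $0<\rho\le1/4$, and assume that the discs $\udisk(s,2\rho)$, $s\in\Sigma$, are pairwise disjoint. Then there are $\rho'\in(0,\rho)$ and a bounded continuous subharmonic function $v<0$ on $\udisk$ that tends to $0$ at $b\udisk$ and is constant on each disc $\udisk(s,\rho')$.
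\end{lemma}

\begin{proof}
The function $h(z)=-(1-|z|^2)^{1/2}$ satisfies $h_{z\bar z}\ge\frac14(1-|z|^2)^{-3/2}$. Put $\tau_s=(1-|s|^2)^{1/2}$. There is an absolute constant $c$ such that on $\udisk(s,2\rho)$
\[
c^{-1}\tau_s\le|h|\le c\,\tau_s,\qquad|\phi_s'(z)|\le(1-|z|^2)^{-1}.
\]
Let $\theta:[0,1]\to[0,1]$ be smooth, equal to $1$ on $[0,\rho]$ and supported in $[0,2\rho)$. The Laplacian of $\theta(|\zeta|)\log|\zeta|$ is bounded below in the sense of distributions. By the estimates above,
\[
w=h+\varepsilon\sum_{s\in\Sigma}\tau_s\,\theta(|\phi_s|)\log|\phi_s|
\]
is therefore subharmonic if $\varepsilon>0$ is small.

Choose $\rho'$ with $\varepsilon\log\rho'<-c+\varepsilon\log\rho$, and put $c_s=\varepsilon\tau_s\log\rho'$. Then $w\le c_s$ on $\udisk(s,\rho')$, and $w>c_s$ on $b\udisk(s,\rho)$. Define $v=\max(w,c_s)$ on $\udisk(s,\rho)$ and $v=w$ elsewhere. This function is continuous, subharmonic and negative, and $|v|$ is at most a constant multiple of $|h|$.
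\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:psh}]
Let $C$ be a hyperbolic component. If $C$ contains no node, blow up a point of $C$. This changes neither the complement of the curve nor $\chi(C)$, since the exceptional curve has the same meridian as $C$. So we may assume that $C$ contains a node.

\smallskip
1. For each node $p\in C$ put $n_p=m(C,p)$ if this number is finite. Otherwise let $n_p$ be an integer so large that the orbifold $C$ with cone points of orders $n_p$ still has negative Euler characteristic. This orbifold is the quotient of $\udisk$ by a cocompact Fuchsian group $\Gamma$. Apply Lemma \ref{lem:flat} to the preimage $\Sigma\subset\udisk$ of the nodes, with $\rho$ small.

The discs $\udisk(s,\rho'/2)$ project to disjoint discs around the nodes. Let $C^\circ\subset C$ be the complement of these discs and $\udisk^\circ\subset\udisk$ its preimage. Then $\udisk^\circ\to C^\circ$ is a connected unramified covering with group $\Gamma$. The function $v$ is locally constant near the boundary circles of $\udisk^\circ$. It is not constant on $\udisk^\circ$, because it is negative and tends to $0$ at $b\udisk$.

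\smallskip
2. The curve $C$ with its nodes removed is Stein. By the theorems of Siu and Docquier--Grauert (see \cite[Chapter 3]{F}), it has a neighbourhood with a holomorphic retraction $r$ onto it. Choose $N$ so that its part over $C^\circ$ is a disc bundle with projection $r$. Let $P$ be this disc bundle with $C^\circ$ removed.

In $U=N\setminus Z$ the set $P$ is bounded by one hypersurface $T_p$ for each node $p\in C$. This hypersurface is homotopy equivalent to a torus, with fundamental group generated by $\mu_C$ and $\mu_{C'}$. The map $r$ kills $\mu_C$ and sends $\mu_{C'}$ to a loop around $p$. By the definition of $m(C,p)$ and $n_p$ we get:
\begin{equation}\label{eq:kernel}
\text{the kernel of }\pi_1(T_p)\to G(Z)\text{ has trivial image in }\Gamma.
\end{equation}

\smallskip
3. Let $\widetilde U$ be the universal covering of $U$, and let $\widetilde P$ be one component of the preimage of $P$. Each boundary component $\widetilde T$ of $\widetilde P$ covers some $T_p$. It is a closed, connected, two-sided hypersurface in a simply connected manifold, so it separates $\widetilde U$. Thus $\widetilde U$ is the union of $\widetilde P$ and of pairwise disjoint connected closed sets $W_{\widetilde T}$, with $W_{\widetilde T}\cap\widetilde P=\widetilde T$.

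By van Kampen's theorem, the quotient of $\pi_1(\widetilde P)$ by the normal closure of the groups $\pi_1(\widetilde T)$ is a quotient of $\pi_1(\widetilde U)$, and so it is trivial. Together with \eqref{eq:kernel} this shows that $\pi_1(\widetilde P)$ has trivial image in $\Gamma$. Hence $r$ lifts to a holomorphic map $\tilde r:\widetilde P\to\udisk^\circ$.

\smallskip
4. Each $\widetilde T$ is mapped by $\tilde r$ to a single boundary circle of $\udisk^\circ$, so $v\circ\tilde r$ is constant near $\widetilde T$. Extend $v\circ\tilde r$ to $W_{\widetilde T}$ by this constant. The result is a bounded continuous plurisubharmonic function on $\widetilde U$.

Finally, every neighbourhood $N'$ of $Z$ contains a smaller disc bundle over $C^\circ$. By path lifting, $\tilde r$ maps the corresponding part of $\widetilde P$ onto $\udisk^\circ$. So the function is not constant there.
\end{proof}

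\begin{corollary}\label{cor:nohyp}
Let $Y$ be a compact complex surface and $D\subset Y$ a connected curve with simple normal crossings. If $X=Y\setminus D$ is Stein and has the density property or the volume density property, then no component of $D$ is hyperbolic.
\end{corollary}

\begin{proof}
Otherwise let $N$ be given by Proposition \ref{prop:psh}. Choose a holomorphically convex compact set $K\subset X$ containing $Y\setminus N$, and a smaller regular neighbourhood $N'$ of $D$ that misses $K$. The inclusion $N'\setminus D\subset N\setminus D$ is a homotopy equivalence, so the preimage of $N'\setminus D$ in the universal covering is connected. It therefore lies in a connected covering of $X\setminus K$. This contradicts Proposition \ref{prop:liouville}.
\end{proof}

\section{The non-hyperbolic case}\label{sec:nonhyp}

We now determine the curves without hyperbolic components, under a minimality assumption. Let $Z$ be as in Section \ref{sec:hyp}. A \emph{chain} is a curve with rational components whose dual graph is a path.

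Suppose that $Z$ is not a chain. A \emph{twig} is a chain $T=T_1+\dots+T_l\subset Z$ such that $T_1$ meets the other components of $Z$ in exactly one point, every other $T_i$ meets them in exactly two points, and $T$ is maximal with these properties. The components that lie in no twig are called \emph{core components}. The curve $T_l$ meets a core component $C$.

A twig or a chain is \emph{admissible} if $T_i^2\le-2$ for all $i$. In this case define
\[
d_{-1}=0,\qquad d_0=1,\qquad d_i=-T_i^2\,d_{i-1}-d_{i-2}.
\]
These integers increase strictly, and consecutive ones are coprime. The \emph{discriminant} of $T$ is $d(T)=d_l\ge2$, and it equals $2$ only for a single $(-2)$-curve.

By Mumford \cite{Mu}, a rational component $E$ with neighbours $E',E''$ gives the relation $\mu_{E'}\mu_E^{E^2}\mu_{E''}=1$, where a missing neighbour is omitted. Hence the part of $N\setminus Z$ over an admissible twig is homotopy equivalent to a solid torus with fundamental group generated by $\mu_{T_1}$, and
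\begin{equation}\label{eq:twig}
\mu_{T_i}=\mu_{T_1}^{d_{i-1}},\qquad\mu_C=\mu_{T_1}^{d(T)}.
\end{equation}

\begin{proposition}\label{prop:shapes}
Assume that $Z$ is not a chain and that its twigs are admissible. For a core component $C$ and a node $p\in C$, we have $m(C,p)=d(T)$ if a twig $T$ is attached at $p$, and $m(C,p)=\infty$ otherwise. If $Z$ has no hyperbolic component, then $G(Z)$ is virtually polycyclic and $Z$ is one of the following:
\begin{enumerate}
\item[(i)] a smooth elliptic curve;
\item[(ii)] a cycle of rational curves;
\item[(iii)] a rational curve with three twigs whose discriminants $a,b,c$ satisfy $1/a+1/b+1/c\ge1$, or with four twigs of discriminant $2$;
\item[(iv)] a chain of at least two curves, with two twigs of discriminant $2$ attached at each end.
\end{enumerate}
\end{proposition}

\begin{proof}
For a core component $C$, let $H_C$ be the fundamental group of the part of $N\setminus Z$ over $C$ and its twigs. By \eqref{eq:twig} this part is homotopy equivalent to a Seifert manifold with regular fibre $\mu_C$. Its base orbifold $O_C$ is $C$ with a cone point of order $d(T)$ for each twig $T$ and a puncture at each remaining node. The element $\mu_C$ is central in $H_C$, and $H_C/\langle\mu_C\rangle$ is the orbifold fundamental group of $O_C$. We refer to \cite[Sections 2 and 3]{Sc} for the facts on orbifolds and Seifert manifolds used below.

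\smallskip
1. Suppose that $C$ is the only core component. Then $G(Z)=H_C$. Since $Z$ is not a chain, $O_C$ has positive genus or at least three cone points. It is therefore a good orbifold, and a loop around a cone point has exactly the order of that point. This gives the values of $m(C,p)$.

If $\chi(C)\ge0$, we are in case (i) or (iii). Then $G(Z)$ is a central extension of a finite or plane crystallographic group by a cyclic group, so it is virtually polycyclic.

\smallskip
2. Suppose that there are several core components. Then every $O_C$ has a puncture. If $C$ is rational and $O_C$ has only one puncture, then $C$ carries at least two twigs, since otherwise $C$ would lie in a twig. So the Euler characteristic of $O_C$ is at most $0$. It is $0$ only if $C$ is rational and $O_C$ has either two punctures and no cone point, or one puncture and two cone points of order $2$.

It follows that loops around cone points have their exact orders, that loops around punctures have infinite order, and that $\mu_C$ has infinite order in $H_C$. Hence the group $\ZZ^2$ of each boundary torus injects into $H_C$. So $G(Z)$ is the fundamental group of a graph of groups with injective edge maps, and each $H_C$ injects into $G(Z)$ by \cite[Chapter I, Section 5]{Se}. This gives the values of $m(C,p)$.

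If no component is hyperbolic, every $O_C$ is of one of the two types above, and we are in case (ii) or (iv). Each torus group has index $1$ or $2$ in the adjacent groups $H_C$. Thus $G(Z)$ is an extension of $\ZZ$ or of the infinite dihedral group by $\ZZ^2$.
\end{proof}

We shall also need to know that meridians do not die in the following situation.

\begin{lemma}\label{lem:meridian}
Let $Z$ be a negative definite tree of rational curves with self-intersections at most $-2$. Then every meridian is non-trivial in $G(Z)$. If some meridian has finite order, then $G(Z)$ is finite.
\end{lemma}

\begin{proof}
If $Z=T_1+\dots+T_l$ is a chain, then $G(Z)=\ZZ/d_l$, and $\mu_{T_i}$ is the class of $d_{i-1}$, which lies strictly between $0$ and $d_l$.

Otherwise we use the preceding proof. Suppose that there are several core components, or that there is one and its orbifold has infinite fundamental group. Then the meridians of the core components have infinite order (see \cite[Lemma 3.2]{Sc} for the second case). By \eqref{eq:twig} so have all other meridians.

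In the remaining case there is one core component $C$, with three twigs and a spherical orbifold. Then $Z$ resolves a quotient singularity \cite{B}. So $G(Z)$ is a finite subgroup of $U(2)$ of even order acting freely on $S^3$, and $\mu_C$ generates its subgroup of scalar matrices. An involution acting freely on $S^3$ is $-\id$, and hence $\mu_C\neq1$. The meridians in the twigs are already non-trivial in the orbifold group, by \eqref{eq:twig}.
\end{proof}

\section{Main theorem and applications}\label{sec:main}

A \emph{completion} of a smooth affine surface $X$ is a smooth projective surface $Y\supset X$ such that $D=Y\setminus X$ has simple normal crossings. The curve $D$ is connected, and by Goodman's theorem \cite{Go} it is the support of an effective ample divisor.

\begin{theorem}\label{thm:main}
Let $X$ be a smooth affine surface with the density property or the volume density property. Then one of the following holds.
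\begin{itemize}
\item[(A)] $X$ has a completion whose boundary has admissible twigs and is of type \textup{(i)}, \textup{(ii)}, \textup{(iii)} or \textup{(iv)} in Proposition \ref{prop:shapes}.
\item[(B)] $X\cong\CC^*\times\CC$.
\item[(C)] $X$ has a completion with a $\PP^1$-fibration over $\PP^1$ whose boundary consists of a section, a smooth fibre, and $k\le2$ connected curves $Z_j$ contained in other fibres. Each $Z_j$ has self-intersections at most $-2$ and is a chain or of type \textup{(iii)} or \textup{(iv)}. If $k=2$, both groups $G(Z_j)$ are finite, and in each of them the meridian of the component meeting the section has order $2$.
\end{itemize}
Moreover:
\begin{itemize}
\item[(a)] Either $X$ carries an $\Aff^1$-fibration, or a finite unramified covering of $X$ is log Calabi--Yau. In particular $\lk(X)\le 0$.
\item[(b)] The fundamental group of $X$ at infinity is virtually polycyclic or a free product of two finite groups.
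\end{itemize}
\end{theorem}

Each of the three cases occurs, for example for $\CC^*\times\CC^*$, $\CC^*\times\CC$ and $\CC^2$ respectively. In case (C) the surface has an $\Aff^1$-fibration over $\CC$ with at most two degenerate fibres.

\begin{proof}
By Corollary \ref{cor:nohyp}, no completion of $X$ has a hyperbolic boundary component.

\smallskip
1. \emph{Choice of a completion.} Starting from any completion $(Y,D)$, contract $(-1)$-curves in the twigs of $D$, or in $D$ itself when it is a chain, as long as there are any. If the resulting $D$ is not a chain and has admissible twigs, Proposition \ref{prop:shapes} gives (A) and (b).

Otherwise a twig, or the chain $D$, contains a curve $E$ with $E^2\ge0$; here we use that $D$ is not negative definite. We claim that, after further modifications of the boundary, $D$ contains a smooth rational curve $F$ with $F^2=0$ that meets the rest of $D$ in exactly one point.

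By blowing up nodes on $E$ (or first any point of $E$, if $D=E$) we arrange that $E^2=0$, keeping $E$ in its twig or chain. If $E$ is not at the free end, let $E'$ be its neighbour towards that end and $E''$ its other neighbour. Blowing up $E\cap E''$ and contracting the strict transform of $E$ replaces $E$ by another $0$-curve and raises $E'^2$ by one. The inverse operation lowers $E'^2$ by one. So we can arrange that $E'^2=0$, and the claim follows by induction.

\smallskip
2. \emph{The boundary in the ruled case.} The curve $F$ is a fibre of a $\PP^1$-fibration of $Y$ over a curve of some genus $g$. The component $S$ of $D$ meeting $F$ is a section, and all other components of $D$ lie in fibres. Contract $(-1)$-curves of $D$ in fibres as long as there are any. Fibres of a $\PP^1$-fibration are trees of smooth rational curves with normal crossings, and a section meets each of them transversally at a smooth point. So we still have a completion.

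Every reducible fibre contains a $(-1)$-curve, and its proper subcurves are negative definite. As $D$ is connected, it follows that
\[
D=S+F_1+\dots+F_r+Z_1+\dots+Z_k,\qquad r\ge1,
\]
where the $F_i$ are smooth fibres and the $Z_j$ are curves as in Lemma \ref{lem:meridian}, lying in distinct fibres and each meeting $S$ once. Since $X$ contains no compact curve, all remaining fibres are irreducible.

We compute $G(D)$ by van Kampen's theorem. Mumford's relation for $F_1$ is $\mu_S=1$. After $\mu_S$ has been killed, the part over $Z_j$ contributes the group $G(Z_j)$. The loop in $S$ around $S\cap Z_j$ becomes the meridian $c_j\in G(Z_j)$ of the component meeting $S$. With $e_i=\mu_{F_i}$, the only further relation is
\[
[a_1,b_1]\cdots[a_g,b_g]\,e_1\cdots e_r\,c_1\cdots c_k=1.
\]
Eliminating $e_1$, we obtain
\begin{equation}\label{eq:free}
G(D)=\mathrm{Free}_{2g+r-1}*G(Z_1)*\dots*G(Z_k).
\end{equation}

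\smallskip
3. \emph{Conclusion in the ruled case.} Let $C$ be a component of $Z_j$. By \eqref{eq:free}, the numbers $m(C,p)$ at the nodes of $Z_j$ are the same whether we compute them in $Z_j$ or in $D$. At a node with $S$ we have $m(C,p)=1$. Hence $Z_j$ has no hyperbolic component. By Proposition \ref{prop:shapes} it is a chain or of type (iii) or (iv), and $G(Z_j)$ is virtually polycyclic. If $g=0$, $r=1$ and $k\le1$, we have proved (C) and (b).

In all other cases every $e_i$ has infinite order in the free product \eqref{eq:free}. Indeed, if $2g+r-1\ge1$, then $e_i$ has non-trivial image in the free factor. Otherwise $k\ge2$, and $e_1^{-1}=c_1\cdots c_k$ is a product of elements of distinct factors, which are non-trivial by Lemma \ref{lem:meridian}. Writing $m_j\ge2$ for the order of $c_j$, we get
\[
0\le\chi(S)=2-2g-r-\sum_{j=1}^k\Bigl(1-\frac1{m_j}\Bigr).
\]
So $g=0$, and there are two possibilities.
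\begin{itemize}
\item $r=2$ and $k=0$. Then $X$ is an $\Aff^1$-bundle over $\CC^*$. Such a bundle is trivial, which gives (B), and $G(D)=\ZZ$.
\item $r=1$, $k=2$ and $m_1=m_2=2$. Then both groups $G(Z_j)$ are finite by Lemma \ref{lem:meridian}. This gives (C), and (b) follows from \eqref{eq:free}.
\end{itemize}

\smallskip
4. \emph{Proof of} (a). In cases (B) and (C) we have an $\Aff^1$-fibration, and so $\lk(X)=-\infty$. Conversely, by Miyanishi and Sugie \cite{MS}, every smooth affine surface with $\lk=-\infty$ has an $\Aff^1$-fibration. It remains to treat case (A) with $\lk(X)\ge0$.

Let $B$ be the bark of $D$, that is, the $\QQ$-divisor supported on the twigs such that $K_Y+D-B$ has degree zero on each of their components. For a twig $T=T_1+\dots+T_l$, adjunction gives $(K_Y+D)\cdot T_1=-1$ and $(K_Y+D)\cdot T_i=0$ for $i>1$. By Cramer's rule the coefficient of $T_l$ in $B$ is $1/d(T)$. Using Proposition \ref{prop:shapes}, we get for every core component $C$
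\[
(K_Y+D-B)\cdot C=-\chi(C)\le0.
\]
If $H$ is an effective ample divisor supported on $D$, it follows that $(K_Y+D-B)\cdot H\le0$.

Let $\sigma$ be a non-zero section of $m(K_Y+D)$, and let $mE$ be its divisor. Write $E=E'+E''$, where $E'$ is supported on the twigs and $E''$ contains none of their components. For each component $T_i$ of a twig,
\[
(E'-B)\cdot T_i=-E''\cdot T_i\le0.
\]
Admissible twigs are negative definite, so $E'\ge B$. Thus $E-B$ is effective and $(E-B)\cdot H\le0$, which forces $E=B$.

Hence $\sigma$ is unique up to a constant factor, so $\lk(X)=0$, and $\sigma$ has no zero in $X$. Let $X'$ be a connected component of $\{\eta\in K_X:\eta^m=\sigma\}$. This is a finite unramified covering of $X$, and its tautological $2$-form vanishes nowhere. The $m$-th power of this form is the pull-back of the logarithmic pluricanonical form $\sigma$, so the form has at most logarithmic poles. Thus $X'$ is log Calabi--Yau.
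\end{proof}

\begin{remark}\label{rem:oka}
The density properties were used only through Proposition \ref{prop:liouville}. A connected covering of an Oka manifold is Oka, and any two of its points lie on an entire curve \cite[Chapter 5]{F}. So it carries no non-constant bounded plurisubharmonic function. Corollary \ref{cor:nohyp} and Theorem \ref{thm:main} therefore also hold if, instead of a density property, we assume that $X\setminus K$ is Oka for arbitrarily large compact sets $K$.
\end{remark}

Our first application is a characterization of the affine plane.

\begin{theorem}\label{thm:plane}
A smooth affine surface with the integral homology of a point and with the density property or the volume density property is isomorphic to $\CC^2$.
\end{theorem}

\begin{proof}
By the work of Miyanishi, Sugie and Fujita \cite{MS,Fu} (see also \cite[Chapter 3]{Mi}), every smooth affine surface with the integral homology of a point, other than $\CC^2$, has $\lk\ge1$. Now apply Theorem \ref{thm:main}(a).
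\end{proof}

The second application concerns surfaces with $\lk=-\infty$, where the Kodaira dimension gives no information.

\begin{theorem}\label{thm:daniel}
Let $p$ be a polynomial of degree $d$ with simple roots, and let $d(n-1)>2n$. Then $X=\{x^ny=p(z)\}\subset\CC^3$ is an Oka surface with neither the density property nor the volume density property. For every sufficiently large compact set $K\subset X$ the complement $X\setminus K$ is not Oka, and it contains an immersed closed holomorphic disc that is not a uniform limit of entire curves in $X\setminus K$.
\end{theorem}

\begin{proof}
Let $z_1,\dots,z_d$ be the roots of $p$. The functions $x$ and $(z-z_j)/x^n$ identify a Zariski open subset of $X$ with $\CC^2$. These $d$ subsets cover $X$, so $X$ is Oka \cite[Section 6.4]{F}.

Consider $\PP^1\times\PP^1$ with coordinates $(x,z)$. For each $j$ blow up $(0,z_j)$, and then blow up $n-1$ times the point where the strict transform of $\{z=z_j\}$ meets the latest exceptional curve. We obtain a completion of $X$ with boundary $D=S+F+Z$. Here $S=\{z=\infty\}$ and $F=\{x=\infty\}$. The curve $Z$ consists of the strict transform $C$ of $\{x=0\}$, with $C^2=-d$, and of $d$ chains of $n-1$ curves of self-intersection $-2$ attached to $C$.

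The hypothesis gives $n\ge2$ and $d\ge3$, so these chains are the twigs of $Z$. Each has discriminant $n$. By \eqref{eq:free} and Proposition \ref{prop:shapes},
\[
\chi(C)=2-d\Bigl(1-\frac1n\Bigr)<0,
\]
whether computed in $Z$ or in $D$. Corollary \ref{cor:nohyp} and Remark \ref{rem:oka} now give all the claims but the last.

For the last one, let $N$ and $u$ be the neighbourhood and the function from Proposition \ref{prop:psh}, and let $K$ contain the complement of $N$. There is an immersed real-analytic arc in $X\setminus K$ with a lift at whose end points $u$ takes different values. It extends to an immersion of a thin closed disc. An entire curve in $X\setminus K$ close to this disc would lift to the universal covering of $N\setminus D$, and $u$ would pull back to a non-constant bounded subharmonic function on $\CC$. This is impossible.
\end{proof}

\begin{remark}
Repeated use of the extension step \cite[Proposition 3.1]{AW} would produce such entire curves whenever $K$ is holomorphically convex, so that step fails for these surfaces. Some condition on $n$ and $d$ is needed in Theorem \ref{thm:daniel}, since the surfaces $xy=p(z)$ and $x^2y=z^2-1$ do have the density property \cite{KK,L}. For $n,d\ge2$, the theorem excludes all cases except $d=2$ and $(n,d)=(2,3),(2,4),(3,3)$.
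\end{remark}

\end{document}
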